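# The Schroeder-Bernstein classes of separable Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Banach spaces which are complementably biembeddable with a given space $X$ form, up to isomorphism, an abelian group. We determine the groups which occur for separable $X$: they are exactly the analytic abelian groups, and each of them occurs for a reflexive $X$. It follows that isomorphism can be a complete analytic equivalence relation on a family of spaces which are all complemented in each other. It also follows that the Schroeder-Bernstein indices of separable spaces are exactly $1,2,\dots,\aleph_0,\aleph_1,2^{\aleph_0}$, and that the Schroeder-Bernstein Property is $\mathbf\Pi^1_2$-complete. The first two consequences settle problems of V. Ferenczi and E. M. Galego.

## 1. Introduction

All Banach spaces are real, and $L(X)$ is the algebra of bounded operators on $X$. The notation $X\sim Y$ means that $X$ and $Y$ are isomorphic, and $X\overset{c}{\sim}Y$ means that each is isomorphic to a complemented subspace of the other. We put $\mathbb N=\{1,2,\dots\}$ and $\Omega=\mathbb N^{\mathbb N}$. Separable Banach spaces are coded by the standard Borel space $\mathfrak B$ of closed subspaces of $C[0,1]$, on which $\sim$ and $\overset{c}{\sim}$ are analytic [4]. For descriptive set theory we refer to [14].

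Let $SB(X)$ be the set of isomorphism classes $[Y]$ of the spaces $Y\overset{c}{\sim}X$. Its cardinality is the Schroeder-Bernstein index $SBI(X)$, and $X$ has the Schroeder-Bernstein Property (SBP) when $SBI(X)=1$.

Gowers [11] gave the first space without the SBP. Among the spaces of Gowers and Maurey [12] there are examples of every finite index, and Galego [10] found one of infinite index. Ferenczi and Galego [8] obtained a separable space of index $2^{\aleph_0}$. They asked which structures $SB(X)$ can have. In particular they asked whether its cardinality can be $\aleph_0$ (Problem 4.1 of [8]), and how complex isomorphism can be within one $\overset{c}{\sim}$-class (Problem 4.2).

### 1.1. The structure of a Schroeder-Bernstein class.

The rule $[X\oplus Z]+[X\oplus Z']=[X\oplus Z\oplus Z']$ turns $SB(X)$ into an abelian group (Proposition 2.1). When $X$ is separable, this group is definable in the following sense.

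**Definition 1.1.** An abelian group $G$ is *analytic* if there is a map $q$ from a standard Borel space onto $G$ such that $\{(x,y,z):q(x)+q(y)+q(z)=0\}$ is analytic. Such a map is a *parametrization* of $G$.

Countable abelian groups are analytic, and so are quotients of Polish abelian groups by analytic subgroups. The same holds for the vector space over $\mathbb Z/2\mathbb Z$ whose basis is the set of classes of an analytic equivalence relation.

Our main result (Theorem 3.12) says that there is no further restriction. *For every analytic abelian group $G$, with any parametrization $q$, there are a separable reflexive space $X$ and a Borel family of spaces $X_p$ such that $q(p)\mapsto[X_p]$ is an isomorphism of $G$ onto $SB(X)$.*

### 1.2. Complexity and cardinality.

Ferenczi, Louveau and Rosendal [9] proved that $\sim$ and $\overset{c}{\sim}$ are complete analytic equivalence relations on $\mathfrak B$. They distinguish their spaces by the $\ell_p$'s which they contain, and this invariant is constant on each $\overset{c}{\sim}$-class. We show that the full complexity of isomorphism already occurs inside one such class (Corollary 4.1).

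We also find all values of $SBI$ for separable spaces (Corollary 4.2). One of our classes has $\aleph_1$ isomorphism types but no perfect set of mutually non-isomorphic members. Finally, the SBP is $\mathbf\Pi^1_2$-complete (Corollary 4.3), so it admits no characterization of lower projective complexity than its definition.

The idea of prescribing an algebra of operators, and then reading off non-isomorphism from a Fredholm index, is due to Gowers and Maurey [12]. Their theorem concerns countable sets of spreads. To compute $SB(X)$ exactly we need uncountably many generators and relations, and we must control all operators on $X$.

We index the generators and relations by branches of a tree, as in the amalgamations of [3] and [9]. We then make square-summable combinations of the corresponding operators bounded. The asymptotic behaviour of an operator is thereby described by a vector of a nonseparable Hilbert space, as happens for the James tree space [13, 16]. Lemma 3.2 adapts an argument of Amemiya and Ito [1] on that space. The norm is of mixed Tsirelson type [18, 2], with the coding of Maurey and Rosenthal [17]. All the estimates we need are proved below.

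Section 2 describes the group, Section 3 contains the construction, and Section 4 the consequences. Two combinatorial lemmas are proved in an appendix.

## 2. On the group structure of $SB(X)$.

The first assertion below is an instance of the Schützenberger group of a semigroup. When $X\sim X^2$, an argument of Cuntz [6] identifies $SB(X)$ with $K_0(L(X))$, a group studied in [12] and [15]. We shall not use this.

**Proposition 2.1.** *For every Banach space $X$, $SB(X)$ is an abelian group with zero $[X]$. If $X$ is separable, this group is analytic.*

**Proof.** Let $Y\sim X\oplus Z$ and $Y'\sim X\oplus Z'$ belong to the class of $X$. Then
$$Y\oplus Z'\sim X\oplus Z\oplus Z'\sim Y'\oplus Z,$$
so the isomorphism type of the middle space depends neither on the choice of $Z$ nor on that of $Z'$. This space contains a complemented copy of $X$. It embeds complementably in $X\oplus Z'\sim Y'$, and hence in $X$. Thus the sum is well defined. It is clearly associative and commutative, with zero $[X]$. If $X\sim Y\oplus Z''$, then $X\oplus Z''\overset{c}{\sim}X$, and $[X\oplus Z'']$ is the opposite of $[Y]$.

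If $X$ is separable, the set $\{Y\in\mathfrak B:Y\overset{c}{\sim}X\}$ is analytic, hence a Borel image of $\Omega$. The relation $[Y]+[Y']+[Y'']=0$ holds if and only if there are $Z,Z'\in\mathfrak B$ with $Y\sim X\oplus Z$, $Y'\sim X\oplus Z'$ and $Y''\oplus Z\oplus Z'\sim X$. This condition is analytic. ∎

Call *presentation* an analytic set $\mathcal R\subset\Omega\cup\Omega^2\cup\Omega^3$ such that every $p\in\Omega$ is an entry of some element of $\mathcal R$. Let $G(\mathcal R)$ be the abelian group generated by $\Omega$ with the relations $p_1+\dots+p_r=0$, for $(p_1,\dots,p_r)\in\mathcal R$. The opposite of a generator is a sum of generators, possibly empty. The same is therefore true of every element of $G(\mathcal R)$.

A parametrization may always be assumed to have domain $\Omega$: multiply the domain by $\Omega$ and apply a Borel isomorphism.

**Lemma 2.2.** *Let $q:\Omega\to G$ be a parametrization. The set $\mathcal R$ of tuples $(p_1,\dots,p_r)$, $r\le3$, with $\sum q(p_i)=0$ is a presentation, and $q$ induces an isomorphism of $G(\mathcal R)$ onto $G$.*

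**Proof.** Completing short tuples by a fixed point of $q^{-1}(0)$ shows that $\mathcal R$ is analytic. By the relations of length two, the class of $p$ in $G(\mathcal R)$ depends only on $q(p)$, and changes sign with $q(p)$. By those of length three, the resulting map $G\to G(\mathcal R)$ is additive. It is the inverse of the map induced by $q$. ∎

## 3. A separable Banach space with prescribed Schroeder-Bernstein group.

### 3.1. Preliminaries.

Fix a presentation $\mathcal R$. Since it is analytic, it is the projection of a tree $\mathbb T=\bigcup_{n\in\mathbb N}\mathbb T_n$, in the following sense. The elements of $\mathbb T_n$ are tuples $s=(s^0,s^1,\dots,s^r)$, with $r=r(s)\in\{1,2,3\}$ and $s^i\in\mathbb N^n$, and $\mathbb T$ is closed under truncation. If $\mathbb T_\infty$ denotes the set of infinite branches, then
$$\mathcal R=\{(w^1,\dots,w^{r(w)}):w\in\mathbb T_\infty\}.$$

**Points.** For $n\in\mathbb N\cup\{\infty\}$, with $\mathbb N^\infty=\Omega$, put
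$$\Lambda_n=\mathbb N^n\sqcup\{(s,i,t):s\in\mathbb T_n,\ 1\le i\le r(s),\ t=0,1,2,\dots\},\qquad H_n=\ell_2(\Lambda_n).$$
A point of $\mathbb N^n$ is its own *label*, and the label of $(s,i,t)$ is $s^i$. The points $(s,i,t)$, $t\ge0$, form the *ray* $(s,i)$.

**Symbols.** For $k\in\mathbb Z$ let $\omega_k=(1+|k|)^2$. The set $\Gamma_n$ of *symbols of level $n$* consists of the following operators on $H_n$:

- the identity $1_n$;
- the matrix units $e_{\lambda\mu}$, which send $e_\mu$ to $e_\lambda$, for points $\lambda,\mu\in\Lambda_n$ with the same label;
- the operators $u_{s,k}=\omega_k^{-1}U_{s,k}$, for $s\in\mathbb T_n$ and $k\in\mathbb Z$. Here $U_{s,k}e_{(s,i,t)}=e_{(s,i,t+k)}$ if $t+k\ge0$, and $U_{s,k}$ vanishes on all other basis vectors.

Truncation of sequences acts on points and on symbols. It makes $\Gamma=\bigsqcup_{n\in\mathbb N}\Gamma_n$ a forest, whose set of branches is $\Gamma_\infty$.

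Let $\Lambda=\bigsqcup_{n\in\mathbb N}\Lambda_n$. Intervals $E\subset\mathbb N$ are always intervals of levels, and $E$ also denotes the corresponding projection on $c_{00}(\Lambda)$. The range $\operatorname{ran}x$ is the smallest interval containing the levels on which $x$ is supported. The notation $x<y$ and the word *successive* refer to ranges.

A *segment* is a finite chain $\sigma=(\gamma_n)_{n\in E}$ of $\Gamma$ over an interval $E$. We write $[\sigma]$ for the operator on $c_{00}(\Lambda)$ which acts as $\gamma_n$ on level $n\in E$, and as $0$ on the other levels. The operator $[\gamma]$, for a branch $\gamma\in\Gamma_\infty$, is defined in the same way.

A *bundle* is a finite family of segments which start at distinct symbols of one level. Its segments are pairwise disjoint. Let
$$\mathcal S=\Big\{\sum_{\sigma\in\mathcal B}a_\sigma[\sigma]:\ \mathcal B\text{ a bundle},\ \sum a_\sigma^2\le1\Big\}.$$
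This set contains the projections on finite intervals. We denote its absolutely convex hull by $\operatorname{aco}\mathcal S$. The next two lemmas are proved in Section 5.

**Lemma 3.1.** *There is an integer $C$, independent of $\mathbb T$, with the following properties.*

(a) *If $n\le\infty$ and $a,b\in c_{00}(\Gamma_n)$, then $\|\sum a_\gamma\gamma\|_{L(H_n)}\le C\|a\|_2$. Moreover $(\sum a_\gamma\gamma)(\sum b_\gamma\gamma)=\sum c_\gamma\gamma$ for some $c\in c_{00}(\Gamma_n)$ with $\|c\|_2\le C\|a\|_2\|b\|_2$.*

(b) *If $S,S'\in\mathcal S$, then $SS'\in C\operatorname{aco}\mathcal S$.*

For $h\in c_{00}(\Gamma)$ and a segment or branch $\sigma$, let $h(\sigma)$ be the sum of $h$ along $\sigma$. Put
$$\|h\|_\Gamma=\sup_{\mathcal B\text{ bundle}}\Big(\sum_{\sigma\in\mathcal B}h(\sigma)^2\Big)^{1/2}.$$

**Lemma 3.2.** *Let $h_q\in c_{00}(\Gamma)$, $q\in\mathbb N$, be supported on successive intervals of levels, with $\|h_q\|_\Gamma\le C$.*

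(a) *Some subsequence converges on every branch, and its limit $\varphi$ belongs to $\ell_2(\Gamma_\infty)$.*

(b) *Suppose that $h_q(\gamma)\to\varphi(\gamma)$ for every $\gamma\in\Gamma_\infty$, and let $\eta>0$. There is an infinite set of indices all of whose finite subsets $F$ satisfy*
$$\Big\|\sum_{q\in F}h_q\Big\|_\Gamma\le(\|\varphi\|_2+\eta)|F|+6C|F|^{1/2}.$$

By Lemma 3.1(a), the map $a\mapsto\sum a_\gamma\gamma$ extends to a bounded map from $\ell_2(\Gamma_\infty)$ into $L(H_\infty)$. This map is injective. Indeed, the coefficient of $1_\infty$ is read on the vectors $e_p$, for $p\in\Omega$ outside a countable set. The coefficient of $u_{w,k}$ is then read far along a ray of $w$, and the remaining coefficients are matrix entries.

We thus regard $\mathfrak A=\ell_2(\Gamma_\infty)$ as a unital Banach algebra of operators on $H_\infty$, up to an equivalent norm. Its elements preserve each space $H^p=\ell_2(\{\lambda\in\Lambda_\infty:\lambda\text{ has label }p\})$.

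Let $\mathfrak J$ be the closed span of the matrix units in $\mathfrak A$. It is an ideal, and it consists of all Hilbert–Schmidt operators which preserve every $H^p$. The operators $U_{w,k}$ commute with each other modulo $\mathfrak J$, so $\mathfrak A/\mathfrak J$ *is commutative*.

### 3.2. The space $X$.

Put $n_0=1$, $m_1=4$, $n_j=(4n_{j-1})^{3m_j}$ and $m_{j+1}=n_j^2$. These integers are powers of $2$. With $\beta_j=(3n_{j-1})^{m_j}$ we have
$$2^{m_j}\ge m_j^2,\qquad n_j\ge4n_{j-1}m_j^2\beta_j .$$

Let $\mathcal G$ be the semigroup generated by the operators $\pm E$, for finite intervals $E$, and the operators $C^{-1}S$, for $S\in\mathcal S$ with rational coefficients. By Lemma 3.1, $\mathcal G\subset\operatorname{aco}\mathcal S$, and each element of $\mathcal G$ acts as a contraction on each $H_n$.

Fix an injection $\operatorname{cod}$ from the set of tuples $(j,g_1,\dots,g_d)$, where $j$ is odd, $d\ge0$ and the $g_i$ are finitely supported rational functionals, into the even integers. We require that $\operatorname{cod}(j,\dots)>j$.

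Let $D$ be the smallest set of finitely supported rational functionals on $c_{00}(\Lambda)$ with the following properties.

(i) $D$ contains those which are supported on one level and have $\ell_2$-norm at most $1$.

(ii) If $f\in D$ and $S\in\mathcal G$, then $f\circ S\in D$.

(iii) If $k$ is even, $d\le n_k$ and $f_1<\dots<f_d$ are in $D$, then $m_k^{-1}\sum f_l\in D$. We call this functional a *$k$-average*.

(iv) Suppose that $j$ is odd, $d\le n_j$, $g_1<\dots<g_d$, and each $g_i$ is a $k_i$-average with $k_i=\operatorname{cod}(j,g_1,\dots,g_{i-1})$. Then $m_j^{-1}\sum g_i\in D$. We call this functional *$j$-special*.

A functional *has weight $k$* if it equals $g\circ S$, where $S\in\mathcal G$ and $g$ is a $k$-average or is $k$-special. Each $f\in D$ either is supported on one level or has a weight, not necessarily unique. If $f$ has weight $k$, then $m_kf$ is a sum of at most $n_k$ successive elements of $D$.

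Let $X$ be the completion of $c_{00}(\Lambda)$ under the norm $\|x\|=\sup_{f\in D}|f(x)|$. By induction, the restriction of any $f\in D$ to a level has $\ell_2$-norm at most $1$. So the spaces $H_n$, with their own norms, form a bimonotone Schauder decomposition of $X$. In particular $X\sim X\oplus\ell_2$.

Every $S\in\mathcal S$, and every $[\gamma]$, has norm at most $C$ on $X$. We write $P_N$ for the projection on the first $N$ levels, and $Q_N=I-P_N$.

Let $\|x\|_{(N)}$ be the supremum of $\sum_{l\le N}\|E_lx\|$ over intervals $E_1<\dots<E_N$. Then
$$\|x\|_{(n_k)}\le m_k\|x\|\quad\text{for even }k,\tag{1}$$
and every $f$ of weight $k$ satisfies
$$|f(x)|\le m_k^{-1}\|x\|_{(n_k)},\qquad |f(x)|\le m_k^{-1}|\operatorname{ran}x|\,\|x\|.\tag{2}$$

A *test sequence* is a sequence of successive vectors $x_r$ of finite range such that $\|x_r\|_{(N_r)}\le1$ for some $N_r\to\infty$.

**Lemma 3.3.** *For every $N$ there is $L$ with the following property. If $v_1<\dots<v_L$ are normalized, there is $x=\sum a_iv_i$ with $|a_i|\le1$, $\|x\|\ge1/4$ and $\|x\|_{(N)}\le1$.*

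**Proof.** Put $K=2N$. Choose an even $k$ with $n_{k-1}\ge K$, and let $d=m_k$ and $L=K^d\le n_k$. For $e\le d$, divide the vectors into consecutive groups of $K^e$, and let $b_e\ge1$ be the largest norm of the sum of a group.

We have $b_0=1$, and (1) gives $b_d\ge K^d/m_k>(K/2)^d$. So $b_{e+1}>Kb_e/2$ for some $e$. Let $x$ be a sum which attains $b_{e+1}$, divided by $2Kb_e$. Then $\|x\|\ge1/4$. An interval cuts at most two of the $K$ subgroups, so $\|x\|_{(N)}\le(K+2N)/2K=1$. ∎

**Lemma 3.4.** *Let $x_1<\dots<x_n$ have norm at most $1$, and let $j\in\mathbb N$ and $\theta\ge0$. Suppose that $|f(\sum_{r\in J}x_r)|\le\theta|J|+2$ for every interval $J$ of indices and every $f$ of weight at least $j$. Then, for every such $J$,*
$$\Big\|\sum_{r\in J}x_r\Big\|\le\max(\theta,m_j^{-2})|J|+2\beta_j .$$

**Proof.** We prove the bound $\max(\theta,2^{-d})|J|+2(3n_{j-1})^d$ by induction on $d$, and then take $d=m_j$. The case $d=0$ is the triangle inequality.

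For the inductive step, only functionals of weight $k<j$ need attention. We use (2). Each of the at most $n_{j-1}$ intervals involved contains the ranges of an interval of the vectors, and cuts at most two other vectors. So the value of the functional is at most
$$\tfrac12\Big(\max(\theta,2^{-d})|J|+n_{j-1}\big(2(3n_{j-1})^d+2\big)\Big)\le\max(\theta,2^{-d-1})|J|+2(3n_{j-1})^{d+1}.\qquad∎$$

A successive sequence $(x_r)$ is *rapidly increasing* if there are $j_1<j_2<\cdots$ such that $\|x_r\|_{(n_{j_r})}\le1$ and $m_{j_{r+1}}\ge2^r|\operatorname{ran}x_r|$. Every test sequence has a rapidly increasing subsequence.

**Lemma 3.5.** *Let $(x_r)$ be rapidly increasing, let $|F|=n_k$, and put $y=\frac{m_k}{2n_k}\sum_{r\in F}x_r$. Then $\|y\|\le1$, and every $f$ of weight $k'\ne k$ satisfies $|f(y)|\le1/m_{\min(k,k')}$.*

**Proof.** Let $f$ have weight $k'$. By (2), $|f(x_r)|\le1/m_{k'}$ if $j_r\ge k'$, and $|f(x_r)|\le2^{-r}$ if $j_{r+1}<k'$. At most one $r$ is in neither case. So, for every finite set $J$,
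$$\Big|f\Big(\sum_{r\in J}x_r\Big)\Big|\le|J|/m_{k'}+2.\tag{3}$$
Lemma 3.4 therefore applies to $(x_r)_{r\in F}$, with $j=k$ and $\theta=1/m_k$. It gives
$$\Big\|\sum_{r\in F}x_r\Big\|_{(n_{k-1})}\le n_k/m_k+n_{k-1}(2\beta_k+2)\le2n_k/m_k.$$
Thus $\|y\|\le\|y\|_{(n_{k-1})}\le1$, and (2) settles the case $k'<k$. If $k'>k$, then (3) gives $|f(y)|\le m_k/2m_{k'}+m_k/n_k\le1/m_k$. ∎

By Lemma 3.5, every subsequence of a test sequence has averages of arbitrarily small norm. Hence *test sequences are weakly null*.

It follows that $X$ is reflexive. The decomposition is boundedly complete by (1). It is shrinking, because averages of longer and longer successive groups from a normalized block sequence form, after division by $2$, a test sequence. A boundedly complete shrinking decomposition with reflexive summands spans a reflexive space [19].

### 3.3. The operators on $X$.

A *test pair* consists of a test sequence $(x_r)$ in $c_{00}(\Lambda)$ and a sequence $(f_r)$ in $D$, such that $x_r$ and $f_r$ are supported in a common finite interval $I_r$, with $I_1<I_2<\cdots$.

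To a test pair we associate $h_r\in c_{00}(\Gamma)$, defined by $h_r(\gamma)=f_r(\gamma x_r)$, where a symbol acts on its own level only. Since $h_r(\sigma)=f_r([\sigma]x_r)$, we have $\|h_r\|_\Gamma\le C$.

For $T\in L(X)$, let $V_T\subset\ell_2(\Gamma_\infty)\times\mathbb R$ be the set of all $(\varphi,c)$ for which some test pair satisfies $h_r\to\varphi$ on every branch and $f_r(Tx_r)\to c$. The next inequality is the main step of the proof.

**Proposition 3.6.** *If $(\varphi,c)$ belongs to the linear span of $V_T$, then $|c|\le\|T\|\,\|\varphi\|_2$.*

**Proof.** The set $V_T$ is stable under multiplication by scalars in $[-1,1]$. We may therefore assume that $c\ge0$ and that $(\varphi,c)$ is the average of $M$ elements of $V_T$, where $M$ is a power of $2$.

Choose terms cyclically from the $M$ corresponding test pairs, each one far enough along its sequence. We obtain a test pair $(x_r,f_r)$ such that $(x_r)$ is rapidly increasing and
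$$\sum_{r\ne r'}|f_r(Tx_{r'})|\le1.\tag{4}$$
Condition (4) can be met because test sequences are weakly null and $Q_Nx\to0$ for each $x\in X$.

Divide the indices into consecutive blocks $B_q$ of length $M$. Put
$$\bar h_q=\frac1M\sum_{r\in B_q}h_r,\qquad c_q=\frac1M\sum_{r\in B_q}f_r(Tx_r).$$
Then $\bar h_q\to\varphi$ on every branch, and $c_q\to c$. Fix $\eta>0$. We keep only an infinite set of blocks on which $c_q>c-\eta$ and the conclusion of Lemma 3.2(b) holds for $(\bar h_q)$.

Let $k$ be even and large, and let $F$ be a union of $n_k/M$ of these blocks. Put
$$y=\frac{m_k}{2n_k}\sum_{r\in F}x_r,\qquad g=\frac1{m_k}\sum_{r\in F}f_r.\tag{5}$$
Every $S\in\mathcal G$ preserves the levels, so $g(Sy)=\frac1{2n_k}\sum_{r\in F}f_r(Sx_r)$. Since $\mathcal G\subset\operatorname{aco}\mathcal S$, for all $k$ beyond some $k_0$ we have
$$|g(Sy)|\le\frac M{2n_k}\Big\|\sum_{B_q\subset F}\bar h_q\Big\|_\Gamma\le\theta_0:=\tfrac12\|\varphi\|_2+\eta\qquad(S\in\mathcal G).\tag{6}$$

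Take an odd $j>k_0$. Choose inductively pairs $(y_i,g_i)$, $i\le n_j$, of the form (5), on successive sets $F_i$, with $k=k_i=\operatorname{cod}(j,g_1,\dots,g_{i-1})$. The $k_i$ are distinct and larger than $j$. We check the hypothesis of Lemma 3.4 for $(y_i)$, with $\theta=\theta_0/m_j$.

Suppose first that $f$ has weight $k>j$. At most one $k_i$ is equal to $k$. By Lemma 3.5,
$$\sum_i|f(y_i)|\le1+n_j/m_{j+1}\le2.$$

Suppose next that $f=(m_j^{-1}\sum_lg'_l)\circ S$ has weight $j$, and put $k'_l=\operatorname{cod}(j,g'_1,\dots,g'_{l-1})$. If $k'_l\ne k_i$, then $|g'_l(Sy_i)|\le1/m_{j+1}$ by Lemma 3.5. All these terms add up to at most $n_j^2/m_{j+1}=1$.

If $k'_l=k_i$, then $l=i$, and the two sequences of functionals agree before the index $i$. So $g'_i=g_i$ for all such $i$, except possibly the last one. By (6), for every interval $J$,
$$\Big|f\Big(\sum_{i\in J}y_i\Big)\Big|\le m_j^{-1}(\theta_0|J|+2).$$

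Lemma 3.4 now gives
$$\Big\|\sum_{i\le n_j}y_i\Big\|\le\frac{n_j}{m_j}\Big(\theta_0+\frac2{m_j}\Big).$$
On the other hand, $m_j^{-1}\sum g_i$ is $j$-special. By (4) and the choice of the blocks,
$$m_j\Big\|T\sum_i y_i\Big\|\ge\sum_{i,i'}g_i(Ty_{i'})\ge\frac{n_j}2(c-\eta)-1.$$
Compare the two estimates, and let $j\to\infty$ and then $\eta\to0$. We obtain $c\le\|T\|\|\varphi\|_2$. ∎

The summands $H_n$ are infinite-dimensional, so we need a substitute for compactness. For a bounded sequence in $X$ put
$$\chi(z_i)=\lim_N\limsup_i\|Q_Nz_i\|.$$
This is a seminorm on bounded sequences, and it does not increase on passing to a subsequence. Define
$$\mathcal H=\{T:\|Q_NT\|\to0\},\qquad\mathcal N=\{T:\chi(Tx_r)=0\text{ for every test sequence }(x_r)\}.$$

**Lemma 3.7.** *For $T\in L(X)$ and $N\in\mathbb N$, we have $TP_N\in\mathcal H$. Consequently $\chi(Tz_i)\le\|T\|\chi(z_i)$, the set $\mathcal H$ is a closed two-sided ideal, and $\mathcal N$ is a left ideal containing $\mathcal H$. The norm of $T$ modulo $\mathcal H$ is $\lim_N\|Q_NT\|$.*

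**Proof.** Suppose that $TP_N\notin\mathcal H$. Then there are $\delta>0$, unit vectors $z_i\in P_NX$ and successive $f_i\in D$ with $f_i(Tz_i)>\delta$. The space $P_NX$ is isomorphic to a Hilbert space. Averaging over signs, we get for all even $k$
$$\delta n_k\le\mathbb E\Big[\Big(\sum_{i\le n_k}\varepsilon_if_i\Big)\Big(T\sum_{i\le n_k}\varepsilon_iz_i\Big)\Big]\le c_N\,m_k\|T\|\,n_k^{1/2},$$
where $c_N$ depends only on $N$. This is impossible, since $m_k^2/n_k\to0$.

The other statements follow from $\|Q_{N'}Tz\|\le\|Q_{N'}TP_N\|\|z\|+\|T\|\|Q_Nz\|$ and from $P_NT\in\mathcal H$. ∎

**Proposition 3.8.** *There is a surjective unital homomorphism $\pi:L(X)\to\mathfrak A$, with kernel $\mathcal N$, such that $\pi([\gamma])=\gamma$ for every $\gamma\in\Gamma_\infty$.*

**Proof.** Let $a\in c_{00}(\Gamma_\infty)$. The branches in its support are distinct from some level on, so $\|Q_N\sum a_\gamma[\gamma]\|\le C\|a\|_2$ for large $N$. Also, the multiplication rules for any two branches (listed in Section 5) hold for their truncations at all large levels. Hence $\gamma\mapsto[\gamma]$ extends to a bounded unital homomorphism $\iota:\mathfrak A\to L(X)/\mathcal H$.

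Write $a\in\mathfrak A$ as an absolutely convergent series of finitely supported elements, and sum suitable tails of the corresponding operators. We get a representative $A$ of $\iota(a)$ which preserves every level. Moreover $f_r(Ax_r)\to\langle a,\varphi\rangle$ for every test pair with $h_r\to\varphi$ on all branches.

Now let $T\in L(X)$. By Proposition 3.6 and the Riesz representation theorem, there is $a\in\mathfrak A$ with $c=\langle a,\varphi\rangle$ for all $(\varphi,c)\in V_T$. Let $A$ be as above. By Lemma 3.2(a), applied to subsequences, $f_r((T-A)x_r)\to0$ for every test pair.

This implies that $T-A\in\mathcal N$. Indeed, suppose that $\chi((T-A)x_r)>\delta>0$ for some test sequence, which we may take in $c_{00}(\Lambda)$ after a perturbation. For every $N$ there is then $x_r$ supported beyond level $N$, and $f\in D$ supported beyond level $N$, with $f((T-A)x_r)>\delta$. An induction produces a test pair which contradicts the previous paragraph.

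Thus every operator is the sum of a level-preserving operator $A$ and an element of $\mathcal N$. Since $A$ commutes with intervals, it maps each test sequence to a multiple of a test sequence. It follows that $\mathcal N$ is also a right ideal, and that $\iota$ induces a surjection $\mathfrak A\to L(X)/\mathcal N$.

Suppose that $a$ is in the kernel of this surjection, and let $\lambda,\mu$ have the same label. The kernel contains $e_{\lambda\lambda}ae_{\mu\lambda}=\langle ae_\mu,e_\lambda\rangle e_{\lambda\lambda}$. But $[e_{\lambda\lambda}]$ fixes a block sequence, so it is not in $\mathcal N$, by Lemma 3.3. Hence all matrix entries of $a$ vanish. The surjection is therefore an isomorphism, and its inverse defines $\pi$. ∎

Let $\mathcal F$ be the ideal of operators which factor through $\ell_2$.

**Lemma 3.9.** *If $T\in\mathcal N$, then $I+T$ is invertible modulo $\mathcal F$.*

**Proof.** If $K\in\mathcal H$, then $K=P_NK+Q_NK$, where $P_NK\in\mathcal F$ and $\|Q_NK\|<1$ for large $N$. So it is enough to prove invertibility modulo $\mathcal H$.

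Suppose that this fails. For some $\tau\in(0,1]$, the operator $W=I+\tau T$ then lies on the boundary of the invertible group of $L(X)/\mathcal H$. It is therefore a topological divisor of zero in that algebra.

Fix $N$, let $L$ be given by Lemma 3.3, and put $\varepsilon=1/(16L)$. There is an operator $B$ of norm $1$ modulo $\mathcal H$ such that $WB$ has norm less than $\varepsilon$ modulo $\mathcal H$. In the image of the unit ball under $B$ we can choose vectors $z_i$ with $\|Q_iz_i\|\ge1/2$. They satisfy $\chi(Wz_i)<\varepsilon$.

Passing to a subsequence, assume that $\alpha(E)=\lim_i\|Ez_i\|$ exists for every finite interval $E$. By (1), $\sup\{\alpha(E):\min E>n\}\to0$ as $n\to\infty$. Hence $\chi(P_{M_i}z_i)=0$ if $M_i\le i$ tends to infinity slowly enough.

The vectors $Q_{M_i}z_i$ have norm at least $1/2$, and $\chi(WQ_{M_i}z_i)<\varepsilon$ by Lemma 3.7. Normalize them, perturb them and pass to a subsequence. We get successive normalized vectors $v_i$, and an integer $N_0$, such that $\|Q_{N_0}Wv_i\|<2\varepsilon$ for all $i$.

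Take any $N'\ge\max(N,N_0)$, and apply Lemma 3.3 to $L$ of the $v_i$ supported beyond level $N'$. The resulting vector $x$ satisfies $\|x\|_{(N)}\le1$, $\|x\|\ge1/4$ and $\|Q_{N'}Wx\|\le1/8$. So $\|Q_{N'}Tx\|\ge1/8$. Doing this for $N=1,2,\dots$ gives a test sequence with $\chi(Tx_N)\ge1/8$, a contradiction. ∎

Recall that two idempotents of a ring are *equivalent* if they can be written as $vu$ and $uv$.

**Lemma 3.10.** *Let $\Pi,\Pi'$ be projections on $X$ such that $\pi(\Pi)$ and $\pi(\Pi')$ are equivalent in $\mathfrak A$. Then $\Pi X\oplus\ell_2\sim\Pi'X\oplus\ell_2$.*

**Proof.** Put $Y=\Pi X$ and $Z=\Pi'X$. Lifting the equivalence, we obtain $A=\Pi'A\Pi$ and $B=\Pi B\Pi'$ such that $BA+I-\Pi$ and $AB+I-\Pi'$ belong to $I+\mathcal N$. By Lemma 3.9, $A:Y\to Z$ has a left and a right inverse modulo $\mathcal F$. It therefore has a two-sided inverse $B'$ modulo $\mathcal F$.

Write $I_Y-B'A=K_2K_1$, with $K_1:Y\to\ell_2$ and $K_2:\ell_2\to Y$. The map $(A,K_1):Y\to Z\oplus\ell_2$ has the left inverse $(z,\xi)\mapsto B'z+K_2\xi$. Hence $Z\oplus\ell_2\sim Y\oplus Y'$, where $Y'$ is the kernel of this left inverse.

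For $(z,\xi)\in Y'$ we have $z=(I_Z-AB')z-AK_2\xi$. So the identity of $Y'$ factors through a Hilbert space, and $Y'\oplus\ell_2\sim\ell_2$. ∎

### 3.4. The main result.

For $\lambda\in\Lambda_\infty$, let $Y_\lambda$ be the range of the projection $[e_{\lambda\lambda}]$. It is the closed span of the vectors $e_{\lambda|n}$, $n\in\mathbb N$. In particular $Y_p$ is defined for $p\in\Omega$, and it depends on $p$ in a Borel way. If $\lambda$ has label $p$, then $[e_{\lambda p}]$ and $[e_{p\lambda}]$ show that $Y_\lambda\sim Y_p$.

Let $w\in\mathbb T_\infty$. The operator $I-[u_{w,0}]+\omega_1[u_{w,1}]$ shifts the rays of $w$ by one step at every level. It has the left inverse $I-[u_{w,0}]+\omega_1[u_{w,-1}]$, whose kernel is $\bigoplus_{i\le r(w)}Y_{(w,i,0)}$. Therefore
$$X\sim X\oplus Y_{p_1}\oplus\dots\oplus Y_{p_r}\qquad\text{for all }(p_1,\dots,p_r)\in\mathcal R.\tag{7}$$
The next lemma shows that no other relations hold.

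**Lemma 3.11.** *If $X\sim X\oplus Y_{p_1}\oplus\dots\oplus Y_{p_d}$, then $p_1+\dots+p_d=0$ in $G(\mathcal R)$.*

**Proof.** There are $A,B\in L(X)$ such that $BA=I$ and the projection $I-AB$ has range isomorphic to $\bigoplus Y_{p_l}$. Thus $I-AB$ is a sum of orthogonal idempotents which are equivalent in $L(X)$ to the $[e_{p_lp_l}]$. Applying $\pi$, we see that $\pi(A)$ is a Fredholm operator on $H_\infty$. Its index on $H^p$ is $-\#\{l:p_l=p\}$.

Remove from $\pi(A)$ its component in $\mathfrak J$. This is a compact perturbation which preserves each $H^p$, so these indices do not change. The remaining operator has the form
$$c\,1_\infty+\sum_{w,k}a_{w,k}u_{w,k},\qquad\sum a_{w,k}^2<\infty.$$
It acts as $c$ on the infinitely many vectors $e_p$, $p\in\Omega$, so $c\ne0$.

On each ray $(w,i)$ it acts as an operator $A_w$ which *does not depend on $i$*. Being a direct summand of a Fredholm operator, $A_w$ is Fredholm. Let $-\kappa_w$ be its index. For all but finitely many $w$ we have $\|A_w-c\|\le|c|/2$. These $A_w$ are uniformly invertible, and have $\kappa_w=0$.

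Adding the indices over the rays with label $p$, we get
$$\#\{l:p_l=p\}=\sum_w\kappa_w\,\#\{i\ge1:w^i=p\}\qquad(p\in\Omega).$$
So $\sum_lp_l=\sum_w\kappa_w(w^1+\dots+w^{r(w)})$ in the free abelian group on $\Omega$. ∎

**Theorem 3.12.** *For every presentation $\mathcal R$, the space $X$ is separable and reflexive, the spaces $X_p=X\oplus Y_p$ satisfy $X_p\overset{c}{\sim}X$, and $p\mapsto[X_p]$ induces an isomorphism of $G(\mathcal R)$ onto $SB(X)$.*

*Consequently, an abelian group is isomorphic to $SB(X)$ for some separable Banach space $X$ if and only if it is analytic.*

**Proof.** Every $p$ occurs in a relation, so (7) gives $X_p\overset{c}{\sim}X$. It also shows that $p\mapsto[X_p]$ induces a homomorphism. Every element of $G(\mathcal R)$ is a sum of generators, so this homomorphism is injective by Lemma 3.11.

To prove that it is surjective, let $Y\overset{c}{\sim}X$. Then $Y\sim X\oplus Z$ and $X\sim X\oplus Z\oplus Z'$ for some $Z,Z'$. So there are $A,B\in L(X)$ with $BA=I$, and a projection $\Pi=\Pi(I-AB)$ with $\Pi X\sim Z$.

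Since $\mathfrak A/\mathfrak J$ is commutative, $\pi(I-AB)\in\mathfrak J$. Hence $\pi(\Pi)\in\mathfrak J$. Being a compact idempotent, $\pi(\Pi)$ has finite rank.

Choose a finite set $F\subset\Lambda_\infty$ which has, for each $p$, as many points of label $p$ as the rank of $\pi(\Pi)$ on $H^p$. Then $\pi(\Pi)$ is equivalent to $\sum_{\lambda\in F}e_{\lambda\lambda}$, by finite rank operators which preserve every $H^p$. These operators belong to $\mathfrak J$.

For large $N$, the operator $\Pi'=Q_N\sum_{\lambda\in F}[e_{\lambda\lambda}]$ is a projection onto a copy of $\bigoplus_{\lambda\in F}Q_NY_\lambda$. Each $Q_NY_\lambda$ has finite codimension in $Y_\lambda$. Lemma 3.10 therefore gives
$$Z\oplus\ell_2\sim\Big(\bigoplus_{\lambda\in F}Y_\lambda\Big)\oplus\ell_2 .$$
Since $X\sim X\oplus\ell_2$, we obtain $Y\sim X\oplus\bigoplus_{\lambda\in F}Y_\lambda$. So $[Y]$ is a sum of classes $[X_p]$.

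The last assertion follows from Proposition 2.1 and Lemma 2.2. ∎

## 4. Some consequences and problems.

For an analytic equivalence relation $E$, let $G_E$ be the vector space over $\mathbb Z/2\mathbb Z$ whose basis is the set of $E$-classes. We parametrize it by finite tuples of points. A tuple represents $0$ exactly when its entries can be matched in $E$-related pairs. So $G_E$ is analytic, and Theorem 3.12 gives the answer to Problem 4.2 of [8].

**Corollary 4.1.** *Let $E$ be an analytic equivalence relation on a standard Borel space. There is a Borel family $(X_x)$ of separable reflexive spaces, all complemented in each other, such that $X_x\sim X_y$ if and only if $xEy$. In particular, isomorphism is a complete analytic equivalence relation on some $\overset{c}{\sim}$-class.*

The next result answers the existence question in Problem 4.1 of [8].

**Corollary 4.2.** *The values of $SBI(X)$ for separable $X$ are exactly the positive integers, $\aleph_0$, $\aleph_1$ and $2^{\aleph_0}$. Moreover, there is a separable reflexive $X$ with $SBI(X)=\aleph_1$ whose $\overset{c}{\sim}$-class contains no uncountable Borel set of mutually non-isomorphic spaces.*

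**Proof.** By the theorem of Burgess [5], an analytic equivalence relation has either at most $\aleph_1$ classes or exactly $2^{\aleph_0}$ classes. This excludes all other values. The groups $\mathbb Z/n\mathbb Z$, $\mathbb Z$ and $\mathbb R$ give the values $n$, $\aleph_0$ and $2^{\aleph_0}$.

Declare two linear orders on $\mathbb N$ to be $E$-equivalent if they are isomorphic or are both ill-founded. This relation is analytic and has $\aleph_1$ classes. Let $X$ be the space associated to $G_E$, so that $SBI(X)=\aleph_1$.

An uncountable Borel set as in the statement would carry a non-atomic probability measure. By the Jankov–von Neumann theorem, we could select measurably, for each of its elements, a tuple of orders representing its class in $G_E$. By the boundedness theorem, every Borel probability on the space of orders is concentrated on countably many $E$-classes. Our measure would thus be concentrated on countably many isomorphism classes, and hence on a countable set. This is a contradiction. ∎

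**Corollary 4.3.** *The set of spaces in $\mathfrak B$ with the SBP is $\mathbf\Pi^1_2$-complete.*

**Proof.** The definition of the SBP is $\mathbf\Pi^1_2$. Conversely, any $\mathbf\Pi^1_2$ subset of $2^{\mathbb N}$ has the form $B=\{z:\forall p\in\Omega\ (z,p)\in A\}$, with $A$ analytic. Let
$$\mathcal R_z=\{(p):(z,p)\in A\}\cup\{(p,p):p\in\Omega\}.$$
Then $G(\mathcal R_z)$ is the vector space over $\mathbb Z/2\mathbb Z$ with basis $\{p:(z,p)\notin A\}$. By Theorem 3.12, the associated space $X^z$ has the SBP if and only if $z\in B$.

It remains to see that $z\mapsto X^z$ can be made Borel. A tree for $A$ provides trees $\mathbb T^z$ for $\mathcal R_z$ which depend continuously on $z$. Use for all $z$ a single function $\operatorname{cod}$, defined on the functionals of the full tree. Membership of a given functional in $D$ is then witnessed by finitely many nodes of $\mathbb T^z$, so it is an open condition on $z$.

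Hence, for each rational vector of the full tree, the norm of its restriction to the points of $\mathbb T^z$ is a Borel function of $z$. Such a family of seminorms defines, up to isometry, a Borel map into $\mathfrak B$; see [7]. ∎

Problem 4.5 of [8] has a short answer which does not use our construction.

**Proposition 4.4.** *The SBP is not a three-space property.*

**Proof.** Let $Z$ be the space of [12] which is isomorphic to its cube but not to its square, and let $M=\ell_2(\ell_1)$. The space $Z$ contains no unconditional basic sequence, so $Z$ and $Z^2$ are totally incomparable with $M$.

An isomorphism between $Z\oplus M$ and $Z^2\oplus M$ would therefore induce a Fredholm operator from $Z$ to $Z^2$. This is excluded by Lemma 3.6 of [8]. Since $Z\oplus M\overset{c}{\sim}Z^2\oplus M$, the space $Z\oplus M$ fails the SBP.

Write $Z=\ell_1/K$. The subspace $\ell_2(K)\subset M$ of $Z\oplus M$ has quotient $Z\oplus\ell_2(Z)\sim\ell_2(Z)$. Both $\ell_2(K)$ and $\ell_2(Z)$ have the SBP, by Pełczyński's decomposition method. ∎

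**Problem 4.5.** Which analytic abelian groups are of the form $SB(X)$ for a separable uniformly convex $X$, or for $X$ with an unconditional basis?

**Problem 4.6.** For separable $X$, the complemented subspaces of the powers $X^n$ form an analytic commutative monoid under direct sum, up to isomorphism. Which monoids arise in this way?

## 5. Appendix.

**Proof of Lemma 3.1.** The operators $U_{s,k}$ with different $s$ act on orthogonal subspaces. Hence
$$\Big\|\sum a_\gamma\gamma\Big\|\le\Big(2+\sum_k\omega_k^{-1}\Big)\|a\|_2.$$

For a point $\lambda=(s,i,t)$, write $\lambda+k=(s,i,t+k)$. Apart from the products with $1_n$, the nonzero products of two symbols are given by
$$e_{\lambda\mu}e_{\mu\nu}=e_{\lambda\nu},\qquad u_{s,k}e_{\lambda\mu}=\omega_k^{-1}e_{\lambda+k,\mu},\qquad e_{\mu\lambda}u_{s,k}=\omega_k^{-1}e_{\mu,\lambda-k},$$
$$u_{s,k}u_{s,l}=\frac{\omega_{k+l}}{\omega_k\omega_l}u_{s,k+l}-\frac1{\omega_k\omega_l}\sum_{i\le r(s)}\ \sum_{\substack{t\ge0\\ t+l<0\le t+k+l}}e_{(s,i,t+k+l),(s,i,t)} .$$
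In the second and third formulas, $\lambda$ lies on a ray of $s$ and the shifted point is required to exist. The double sum has at most $3|k|$ terms.

Let $\|a\|_2,\|b\|_2\le1$, and expand $(\sum a_\gamma\gamma)(\sum b_\gamma\gamma)$ by these rules, without collecting terms. We divide the terms into groups, so that no symbol occurs twice in a group. The *size* of a group is the $\ell_2$-norm of its coefficients.

- The terms with first factor $1_n$ form one group, and the other terms with second factor $1_n$ form another. Each has size at most $1$.
- The products $e_{\lambda\mu}e_{\mu\nu}$ are grouped according to $\mu$. By the Cauchy–Schwarz inequality, the sizes add up to at most $1$.
- The products $u_{s,k}e_{\lambda\mu}$ are grouped according to $k$, and so, separately, are the products $e_{\mu\lambda}u_{s,k}$. Each group has size at most $\omega_k^{-1}$.
- The leading terms of $u_{s,k}u_{s,l}$ with $|k|\le|l|$ are grouped according to $k$. Since $\omega_{k+l}\le4\omega_l$, each group has size at most $4\omega_k^{-1}$. Those with $|l|<|k|$ are grouped in the same way according to $l$.
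- The remaining terms of $u_{s,k}u_{s,l}$ are grouped according to $(k,l)$. Each group has size at most $(3|k|)^{1/2}\omega_k^{-1}\omega_l^{-1}$.

The sum of all sizes is bounded by an absolute constant. This proves (a).

For (b), we may discard the levels below the higher of the two starting levels. So assume that both bundles start at level $N$. Let $\sigma$ and $\sigma'$ be segments starting at $\gamma$ and $\gamma'$.

Each matching condition in the multiplication rules (equality of two points, equality of two nodes, or a point lying on a ray of a node) passes from a level to the lower ones. The coefficients, and the conditions on $t$, do not depend on the level. Hence, if $\gamma\gamma'=\sum c\,\gamma''$ is the expansion above, then $[\sigma][\sigma']=\sum c\,[\sigma'']$, where $\sigma''$ is a segment starting at $\gamma''$.

The segments which come from one group start at distinct symbols of level $N$, so they form a bundle. Each group therefore contributes its size times an element of $\mathcal S$. ∎

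**Proof of Lemma 3.2.** Let $I_1<I_2<\cdots$ be finite intervals on which the $h_q$ are supported.

(a) Finitely many distinct branches are disjoint from some level on. So $\sum_{\gamma\in F}h_q(\gamma)^2\le C^2$ for each finite $F\subset\Gamma_\infty$ and all large $q$.

Fix $\delta>0$. As long as there is a new branch with $\limsup|h_q(\gamma)|>\delta$, pass to a subsequence on which $|h_q(\gamma)|>\delta$. This process stops after at most $C^2/\delta^2$ steps. Do this for $\delta=1,1/2,\dots$ and diagonalize. We get a subsequence which tends to $0$ on all but countably many branches. A further diagonalization gives a limit $\varphi$, and $\|\varphi\|_2\le C$.

(b) Suppose first that $\varphi=0$. Say that a segment is *$\delta$-heavy at $q$* if it passes through all levels of $I_q$ and $|h_q(\sigma)|>\delta$.

*Claim. For each $\delta>0$, every infinite set of indices contains an infinite set $M$ such that no segment is $\delta$-heavy at two elements of $M$.*

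Let $\Delta_q$ be the set of symbols of level $\min I_q$ at which there starts a segment with $|h_q(\sigma)|>\delta$. It has at most $C^2/\delta^2$ elements, which we enumerate. Colour a pair $q<q'$ by the least $l$ such that the chain of predecessors of the $l$-th element of $\Delta_{q'}$ is $\delta$-heavy at $q$. Use the colour $0$ if there is no such $l$. By Ramsey's theorem there is an infinite monochromatic set $M$. If its colour is $0$, the claim holds.

Otherwise, for each $q'\in M$ there is a chain which is $\delta$-heavy at all $q<q'$ in $M$. At level $\min I_q$ this chain passes through the finite set $\Delta_q$. By a diagonal argument, a subsequence of these chains converges to a branch $\gamma$. Then $|h_q(\gamma)|>\delta$ for all $q\in M$, which contradicts $\varphi=0$. The claim is proved.

Now choose inductively indices $q_1<q_2<\cdots$, numbers $\delta_t>0$ and infinite sets $M_1\supset M_2\supset\cdots$. We require that $q_{t+1}\in M_t$, that $M_t$ satisfies the claim for $\delta_t$, and that $\sum_ts_t\delta_t^2\le\eta^2$, where $s_t=|\operatorname{supp}h_{q_t}|$.

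Let $F\subset\mathbb N$ be finite, and let $\mathcal B$ be a bundle. For $\sigma\in\mathcal B$, let $t(\sigma)$ be the first $t\in F$ such that $\sigma$ meets $\operatorname{supp}h_{q_t}$. Segments with no such $t$ may be ignored. At most $s_t$ segments have $t(\sigma)=t$.

Among the $t\in F$ with $t>t(\sigma)$, there is at most one for which $\sigma$ passes through a nonempty proper part of $I_{q_t}$. There is also at most one for which $\sigma$ is $\delta_{t(\sigma)}$-heavy at $q_t$. Hence
$$\Big|\sum_{t\in F}h_{q_t}(\sigma)\Big|\le3\Big(\sum_{t\in F}h_{q_t}(\sigma)^2\Big)^{1/2}+|F|\,\delta_{t(\sigma)}.$$
Taking the $\ell_2$-norm over $\sigma\in\mathcal B$, we obtain
$$\Big\|\sum_{t\in F}h_{q_t}\Big\|_\Gamma\le3C|F|^{1/2}+\eta|F|.\tag{8}$$

In the general case, enumerate the support of $\varphi$ as $\gamma^1,\gamma^2,\dots$. Choose $l_q$ increasing to the cardinality of this support, so slowly that the symbols $\gamma^l|\min I_q$, $l\le l_q$, are distinct. Let $h'_q$ take the value $\varphi(\gamma^l)$ at $\gamma^l|\min I_q$ for $l\le l_q$, and vanish elsewhere.

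Then $\|h'_q\|_\Gamma\le\|\varphi\|_2\le C$. Also $h'_q(\gamma)\to\varphi(\gamma)$ for every branch $\gamma$. Indeed, $\gamma$ eventually separates from each $\gamma^l\ne\gamma$, and the values $\varphi(\gamma^l)$ are square-summable. Apply (8) to the sequence $h_q-h'_q$, with $2C$ in place of $C$, and conclude by the triangle inequality. ∎
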